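\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{TheoremIntro}{Theorem}
\renewcommand{\theTheoremIntro}{\Alph{TheoremIntro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\M}{\mathfrak M}
\newcommand{\T}{\mathsf T}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{Step #1.} }

\begin{document}

\title[Fractional Sobolev inequalities on convex domains]{Uniqueness and stability of optimal functions in fractional Sobolev inequalities on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider subcritical Sobolev inequalities with an integer exponent for the fractional Laplacian on a bounded convex domain, with zero exterior data. If the domain has a centre, for instance if it is symmetric about a point, we prove that the optimal function is unique up to a constant factor. The result holds in any dimension and for any order, outside any perturbative regime, and it extends to the inequalities associated with Lane-Emden systems. As a consequence, the deficit controls a power of the distance to the optimal functions. The Green function is approximated by mixtures of Gaussian kernels, for which a solution defines a random field on an infinite tree. Two such fields are compared by an optimal coupling and an improved Poincar\'e inequality. A topological argument carries uniqueness to the limit.
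\end{abstract}

\maketitle

\section*{Foreword}

A stability estimate bounds a deficit from below by a distance to the optimal functions, so one first has to know these functions. For the inequalities studied by Bonforte, Dolbeault, Nazaret and Simonov in~\cite{BDNS} they are explicit, and the quantitative theory in the whole space is now well developed, see~\cite{BE,DEFFL}. On a bounded domain nothing is explicit, and the first question is whether there is one optimal function or several. For the Dirichlet energy on a convex domain, this is part of a conjecture of Dancer which has just been proved in the plane. For the fractional Laplacian the local tools are missing and, as far as we know, uniqueness had been obtained only in balls or in asymptotic regimes.

We answer the question for integer exponents on convex domains with a centre. This falls short of a complete solution: other exponents and other convex domains are not covered. Moreover our stability estimate, unlike those of~\cite{BDNS}, is not constructive.

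\section*{Introduction}

Let $d\ge1$, $\sigma\in(0,1)$ and $\mu\ge0$. Throughout the paper, $\Omega\subset\R^d$ is a bounded, open, convex set which is \emph{centred}: the group $\mathsf G$ of the linear isometries preserving $\Omega$ fixes no vector except $0$. Any convex domain with $\Omega=-\Omega$ is centred, and so is a regular simplex. On
\[
\cH:=\{f\in\mathrm H^\sigma(\R^d)\,:\,f=0\mbox{ a.e. outside }\Omega\}\,,\quad\|f\|_\cH^2:=\|(-\Delta)^{\sigma/2}f\|_2^2+\mu\,\|f\|_2^2\,,
\]
we consider the \emph{fractional Sobolev inequality} with optimal constant $\mathsf S$,
\begin{equation}\label{S}\tag{S}
\delta[f]:=\|f\|_\cH^2-\mathsf S\,\|f\|_{p+1}^2\ge0\,.
\end{equation}

\begin{TheoremIntro}\label{A}
Let $p\ge2$ be an integer such that $(p+1)\,(d-2\,\sigma)<2\,d$. The optimal functions in~\eqref{S} are the multiples of a single function $u$, which solves
\begin{equation}\label{LE}\tag{E}
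(-\Delta)^\sigma u+\mu\,u=u^p\,,\quad u>0\quad\mbox{in}\quad\Omega\,,\quad u\in\cH\,.
\end{equation}
Any solution of~\eqref{LE} at which the linearized operator has a trivial kernel in $\cH$ is equal to $u$.
\end{TheoremIntro}

\noindent This covers $p=2$ if $d<6\,\sigma$ and $p=3$ if $d<4\,\sigma$, for instance on all ellipsoids and boxes. It also shows that $u$ has all the symmetries of $\Omega$, including those which do not come from reflections.

\begin{TheoremIntro}\label{B}
Under the assumptions of Theorem~\ref{A}, there are $\kappa>0$ and $\nu\ge2$ such that
\[
\delta[f]\ge\kappa\,\|f\|_\cH^{2-\nu}\,\inf_{c\in\R}\|f-c\,u\|_\cH^\nu\quad\forall\,f\in\cH\setminus\{0\}\,.
\]
\end{TheoremIntro}

Both results follow from a statement with two exponents. Let $\G$ be the Green operator of $(-\Delta)^\sigma+\mu$ on $\cH$, with kernel extended by zero outside $\Omega\times\Omega$.

\begin{TheoremIntro}\label{C}
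Let $p$, $q\ge1$ be integers such that $p\,q>1$ and
\[
\frac1{p+1}+\frac1{q+1}>1-\frac{2\,\sigma}d\,.
\]
The norm of $\G:\mathrm L^{(q+1)/q}(\Omega)\to\mathrm L^{p+1}(\Omega)$ is achieved by a function which is unique up to a constant factor.
\end{TheoremIntro}

\noindent In other words, the fractional Lane-Emden system $u=\G(v^q)$, $v=\G(u^p)$ has exactly one positive solution of least energy.

\medskip Let us outline the strategy. In Section~\ref{Sec1} we show that uniqueness of the optimal function holds for any limit of operators whose Euler-Lagrange system has only one solution. Uniqueness does not pass to limits in general. It does here because the optimal set is both contractible and real analytic. In Section~\ref{Sec2} we approximate $\G$ by mixtures of Gaussian kernels in which the logarithms of the variances have a log-concave law. Section~\ref{Sec3} is the core of the proof. For such kernels a solution defines a random field of positions and variances on a tree with degrees $p+1$ and $q+1$. The energy of this field is not convex. However, it is convex in the positions and, once these have been integrated out, it is convex in the logarithms of the variances. Each property is used in one coupling argument. The theorems are proved in Section~\ref{Sec4} and the restrictions are discussed in Section~\ref{Sec5}.

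\section{Optimal functions by variational methods}\label{Sec1}

From now on, $p$ and $q$ are positive integers with $p\,q>1$, and $a:=(q+1)/q$. In this section $\K:\mathrm L^a(\R^d)\to\mathrm L^{p+1}(\R^d)$ is a nonzero compact operator which preserves nonnegativity. Let $\Lambda$ be its norm and
\[
\mathcal B:=\{h\ge0\,:\,\|h\|_a\le1\}\,,\quad J(h):=\|\K h\|_{p+1}\,,\quad\M:=\{h\in\mathcal B\,:\,J(h)=\Lambda\}\,.
\]
Since $\K$ is compact and $\mathrm L^a$ is uniformly convex, any maximizing sequence in $\mathcal B$ has a subsequence which converges strongly to a point of $\M$. In particular $\M$ is nonempty and compact.

\subsection{The Euler-Lagrange system and an iteration}

On $X:=\mathrm L^{p+1}\times\mathrm L^{q+1}$ we consider the polynomial system
\begin{equation}\label{Sys}
(u,v)=\T(u,v):=\big(\K(v^q),\K^*(u^p)\big)\,.
\end{equation}
A solution is called \emph{positive} if it is nonnegative and nonzero. For $h\in\mathcal B$ with $J(h)>0$, let
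\[
\ell_h:=J(h)^{-p}\,\K^*\big((\K h)^p\big)\,,\quad\Phi(h):=\ell_h^q/\|\ell_h^q\|_a\,.
\]
The map $\Phi$ is continuous from the weak to the strong topology.

\begin{lemma}\label{Lem:Iter}
{\rm (i)} We have $J\ge J(h)$ on the segment $[h,\Phi(h)]$, and $J(\Phi(h))>J(h)$ unless $\Phi(h)=h$.

{\rm (ii)} The map $(u,v)\mapsto v^q/\|v^q\|_a$ is a homeomorphism from the positive solutions of~\eqref{Sys} onto the fixed points of $\Phi$. There is $m_\star>0$ such that $\M$ corresponds to the positive solutions with $\int v^{q+1}=m_\star$.

{\rm (iii)} A solution of~\eqref{Sys} is nonnegative if $\|u_-\|_{p+1}<\varepsilon_0$, where $\varepsilon_0>0$ depends only on $p$, $q$ and an upper bound for $\Lambda$.
\end{lemma}

\begin{proof}
By H\"older's inequality, $J(g)\ge\int\ell_h\,g$, with equality if $g=h$. Moreover $\Phi(h)$ is the unique maximizer of $g\mapsto\int\ell_h\,g$ on $\mathcal B$. This proves~(i).

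If $\Phi(h)=h$, then $(\lambda^q\,\K h,\lambda\,h^{1/q})$ solves~\eqref{Sys} for exactly one $\lambda>0$, because $p\,q\ne1$. Conversely, a positive solution gives a fixed point $h$. With $m=\int v^{q+1}=\int u^{p+1}$, we find $J(h)=m^{(1-p\,q)/((p+1)(q+1))}$, which proves~(ii).

Finally, $u\ge-\,\K(v_-^q)$ and $v\ge-\,\K^*(u_-^p)$. Hence $\|v_-\|_{q+1}\le\Lambda\,\|u_-\|_{p+1}^p$ and $\|u_-\|_{p+1}\le\Lambda^{1+q}\,\|u_-\|_{p+1}^{p\,q}$, which proves~(iii).
\end{proof}

\subsection{The optimal set is analytic}

\begin{lemma}\label{Lem:Analytic}
The set $\M$ is homeomorphic to a compact real analytic subset of a finite dimensional space.
\end{lemma}

\begin{proof}
Let $\M'\subset X$ be the set of the solutions corresponding to $\M$. It lies in a ball of some radius $R$ centred at $0$. Since $\K$ and $\K^*$ are compact, there is a projection $\Pi$ of finite rank and norm one such that $(1-\Pi)\,\T$ is bounded by $R/2$ and $1/2$-Lipschitz on the ball of radius $3\,R$. For $\xi\in\Pi X$ with $\|\xi\|<2\,R$, the equation $\eta=(1-\Pi)\,\T(\xi+\eta)$ has a unique solution $\eta(\xi)$ with $\|\eta\|\le R$. It is analytic in $\xi$ by the implicit function theorem. Any solution of~\eqref{Sys} of norm less than $2\,R$ has the form $\xi+\eta(\xi)$.

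By Lemma~\ref{Lem:Iter},~(iii), the solutions close to $\M'$ are positive. Near $\Pi\M'$, the set $\Pi\M'$ is therefore defined by the analytic equations $\xi=\Pi\,\T(\xi+\eta(\xi))$ and $\int v^{q+1}=m_\star$.
\end{proof}

\subsection{Uniqueness in the limit}

We use two classical facts. A compact real analytic set can be triangulated~\cite{Loj64}. If its dimension is $k$, its $k$-th homology group with coefficients in $\mathbb Z/2\mathbb Z$ is not trivial~\cite{BH}.

\begin{proposition}\label{Prop:Limit}
Assume that $\K$ is the limit in norm of compact, nonnegativity preserving operators $\K_n$, for each of which~\eqref{Sys} has only one positive solution. Then $\M$ is a single point. Any positive solution $w$ of~\eqref{Sys} such that $1-\T'(w)$ is invertible corresponds to this point.
\end{proposition}

\begin{proof}
\step1 \emph{Contraction in a superlevel set.} Fix $\varepsilon\in(0,\Lambda/3)$ and $n$ such that $\|\K_n-\K\|<\varepsilon$. We use an index $n$ for the objects associated with $\K_n$. The map $\Phi_n$ has a unique fixed point $h_n$, which is the unique maximizer of $J_n$ on $\mathcal B$.

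For $h\in\M$, the orbit $\Phi_n^j(h)$ is relatively compact and $J_n$ is nondecreasing along it. Any limit point $g$ satisfies $J_n(\Phi_n(g))=J_n(g)$, so that $g=h_n$. Hence $J_n(\Phi_n^j(h))$ increases to $\Lambda_n$, uniformly on $\M$ by Dini's theorem. It follows that $\Phi_n^j\to h_n$ uniformly on $\M$.

We deform the inclusion of $\M$ into $\Phi_n^j$, with $j$ large, along the segments of Lemma~\ref{Lem:Iter},~(i), and then linearly into the constant map $h_n$. During this homotopy $J_n\ge\Lambda-2\,\varepsilon$. Thus $\M$ can be contracted to a point inside $\mathcal U_\varepsilon:=\{h\in\mathcal B:J(h)\ge\Lambda-3\,\varepsilon\}$.

\step2 \emph{Topology.} By Lemma~\ref{Lem:Analytic}, $\M$ is homeomorphic to a finite polyhedron, so it is a retract of one of its neighbourhoods in $\mathcal B$. This neighbourhood contains $\mathcal U_\varepsilon$ if $\varepsilon$ is small. By Step~1, $\M$ is contractible. Its homology forces its dimension to be zero, so it is a point.

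\step3 \emph{Nondegenerate solutions.} By the implicit function theorem, $w$ is a limit of solutions $w_n$ of the system for $\K_n$. For $n$ large they are positive by Lemma~\ref{Lem:Iter},~(iii), so they correspond to the maximizers $h_n$. A limit of these belongs to $\M$.
\end{proof}

\subsection{Bibliographical comments}

The map $\Phi$ is the nonlinear power method of~\cite{Boyd}. The finite dimensional reduction is the one of Lyapunov and Schmidt.

\section{Gaussian mixtures and the carr\'e du champ}\label{Sec2}

Here we introduce the approximating kernels and the concavity property which they enjoy.

\subsection{Regular kernels}

Let $\gamma(s;x):=(4\,\pi\,e^s)^{-d/2}\exp(-\,e^{-s}\,|x|^2/4)$ be the heat kernel at time $e^s$. A \emph{potential} is a $\mathsf G$-invariant function $V$ on $\R^d$ with Lipschitz gradient, such that $V-\varepsilon\,|x|^2$ is convex for some $\varepsilon>0$.

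Take an integer $N\ge1$, potentials $V_0,\dots,V_N$, a bounded open interval $I$ and a smooth, strictly convex function $U$ on $I^N$. We assume that $U\to+\infty$ at the boundary and that $\int|\nabla U|^2\,e^{-U}<\infty$. Let
\begin{equation}\label{Chain}
\mathsf c(s,x):=e^{-U(s)}\prod_{j=0}^Ne^{-V_j(x_j)}\prod_{j=1}^N\gamma(s_j;x_j-x_{j-1})\,.
\end{equation}
We call \emph{regular} the operator with kernel
\[
K(x_0,x_N):=\int\mathsf c(s,x)\,ds_1\cdots ds_N\,dx_1\cdots dx_{N-1}\,.
\]
We have $0<K(x,y)\le C\,e^{-V_0(x)-V_N(y)}$. The norm of an integral operator from $\mathrm L^a$ to $\mathrm L^{p+1}$ is bounded by the $\mathrm L^{p+1}_x\mathrm L^{q+1}_y$ norm of its kernel, and the operator is compact if this norm is finite. Regular operators are therefore compact.

\begin{proposition}\label{Prop:Approx}
Under the assumptions of Theorem~\ref{C}, $\G$ is a limit of regular operators in the norm of operators from $\mathrm L^a(\R^d)$ to $\mathrm L^{p+1}(\R^d)$.
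\end{proposition}

\begin{proof}
We make four successive approximations. In the last three the kernels converge almost everywhere and are dominated by $C\exp(-\,\mathrm{dist}(x,\Omega)^2-\mathrm{dist}(y,\Omega)^2)$, so the operators converge in norm.

\step1 \emph{Truncation in time.} Let $S_T:=e^{-T(-\Delta)^\sigma}$ on $\R^d$, and let $P_T$ be the semigroup on $\mathrm L^2(\Omega)$ associated with the form $\|(-\Delta)^{\sigma/2}f\|_2^2$ on $\cH$. Kato's product formula~\cite{Kato} states that $(\mathbf 1_\Omega\,S_{T/n}\,\mathbf 1_\Omega)^n\to P_T$ strongly. Along $n=2^j$ the kernels decrease, so they converge almost everywhere and are bounded by the kernel of $S_T$.

For $T\le1$, the norm of $P_T$ from $\mathrm L^a$ to $\mathrm L^{p+1}$ is thus at most $C\,T^{-\beta}$, where $\beta=\frac d{2\sigma}\big(1-\frac1{p+1}-\frac1{q+1}\big)<1$. For $T\ge1$ it decays exponentially, because the bottom of the spectrum is positive. Hence $\G=\int_0^\infty e^{-\mu T}\,P_T\,dT$ can be replaced by the integral over a compact interval of $(0,\infty)$. Up to a constant factor, this integral is $\E\,P_T$, where the random variable $r=\log T$ has a density proportional to $\exp(r-\mu\,e^r)$ on an interval. This density is log-concave.

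\step2 \emph{Discretization.} We replace $P_T$ by $(\mathbf 1_\Omega\,S_{T/n}\,\mathbf 1_\Omega)^n$, with $n=2^j$ large.

\step3 \emph{Pareto variances.} We have $S_T=\E\exp(T^{1/\sigma}\tau\,\Delta)$, where $\E\,e^{-\lambda\tau}=e^{-\lambda^\sigma}$. Let $\mathsf e_1,\mathsf e_2,\dots$ be independent standard exponential variables and
\[
\tau_m:=\big(m\,\Gamma(1-\sigma)\big)^{-1/\sigma}\sum_{i=1}^me^{\mathsf e_i/\sigma}\,.
\]
Since $1-\E\exp(-\lambda\,e^{\mathsf e_1/\sigma})\sim\Gamma(1-\sigma)\,\lambda^\sigma$ as $\lambda\to0$, $\tau_m$ converges in law to $\tau$. Bounding the sum from below by its largest term gives $\mathbb P(\tau_m\le t)\le\exp(-\,t^{-\sigma}/\Gamma(1-\sigma))$. All negative moments of $\tau_m$ are thus bounded, and we may replace $\tau$ by $\tau_m$ in each factor $S_{T/n}$.

By the semigroup property of the heat kernel, the resulting operator is a multiple of
\[
\E\big[w_0\,e^{t_1\Delta}\,w_1\cdots w_{N-1}\,e^{t_N\Delta}\,w_N\big]\,,\quad\log t_j=\tfrac1\sigma\,(\log T+\mathsf e_j)+\mbox{const}\,.
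\]
Here $N=n\,m$, $w_j=\mathbf 1_\Omega$ if $m$ divides $j$, and $w_j=1$ otherwise. The vector $(\log t_j)_j$ is an affine image of a log-concave vector. It has a log-concave density $\rho$, supported in $[\,\underline s+1,\infty)^N$ for some $\underline s$.

\step4 \emph{Smoothing.} Let $\varepsilon\to0$. We replace $1$ by $e^{-\varepsilon|x|^2}$ and $\mathbf 1_\Omega$ by $\exp(-\,\varepsilon\,|x|^2-\varepsilon^{-1}\mathrm{dist}(x,\Omega)^2)$. With $I=(\underline s,1/\varepsilon)$, we replace $\rho$ by
\[
e^{-U(s)}:=\rho_\varepsilon(s)\,\exp\Big(-\sum_{j=1}^N\Big(\frac\varepsilon{s_j-\underline s}+\frac\varepsilon{\varepsilon^{-1}-s_j}\Big)\Big)\,\mathbf 1_{I^N}(s)\,,
\]
where $\rho_\varepsilon$ is the convolution of $\rho$ with a Gaussian of variance $\varepsilon$. Then $e^{-U}\to\rho$ in $\mathrm L^1$ and the operator is regular. A constant factor can be absorbed in $U$.
\end{proof}

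\subsection{An improved Poincar\'e inequality and its consequence}

Let a probability measure on $\R^n$ have density $\exp(-\frac12\,x\cdot Ax-W(x))$, where $A$ is positive definite and $W$ is convex. Cordero-Erausquin, Fradelizi and Maurey proved in~\cite{CFM} that
\begin{equation}\label{CFM}
\mathrm{Var}(F)\le\tfrac12\,\E\big[\nabla F\cdot A^{-1}\nabla F\big]\quad\mbox{if}\quad\E[\nabla F]=0\,.
\end{equation}
The factor $1/2$ comes from the \emph{carr\'e du champ} method. Indeed, take $A=\mathrm{Id}$, $\E F=0$, and let $\mathsf L\,w=-\,F$, where $\mathsf L$ is the associated diffusion operator. Bochner's formula and the Poincar\'e inequality give $\E F^2\ge\E\big[|\mathrm D^2w|^2+|\nabla w|^2\big]\ge2\,\E|\nabla w-\E\nabla w|^2$, while $\E F^2=\E[\nabla F\cdot(\nabla w-\E\nabla w)]$.

Consider a finite graph with a potential $V_i$ at each vertex $i$. For an edge $e=\{i,j\}$, let
\[
E_e(s,x):=\tfrac14\,e^{-s_e}\,|x_i-x_j|^2\,,\quad Z(s):=\int\exp\Big(-\sum_iV_i(x_i)-\sum_eE_e(s,x)\Big)\,dx\,.
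\]
We denote by $\E_s$ the expectation for the corresponding Gibbs measure.

\begin{lemma}\label{Lem:B}
The function $\log Z$ is concave. In particular,
\begin{equation}\label{Mono}
\sum_e(s_e-s'_e)\,\big(\E_s[E_e(s,\cdot)]-\E_{s'}[E_e(s',\cdot)]\big)\le0\quad\forall\,s,\,s'\,.
\end{equation}
If all $V_i-\varepsilon\,|x|^2$ are convex, then $\E_s|x_i|^4\le C(d,\varepsilon)$.
\end{lemma}

\begin{proof}
The Gibbs measure is invariant under the diagonal action of $\mathsf G$. Since $\Omega$ is centred, $\E_s[x]=0$. Fix $\xi=(\xi_e)$ and let $F:=\sum_e\xi_e\,E_e$. Its gradient is linear, so $\E_s[\nabla F]=0$. We apply~\eqref{CFM} with $\frac12\,x\cdot Ax=\varepsilon\,|x|^2+\sum_eE_e(s,x)$. Maximizing edge by edge, we get
\[
\nabla F\cdot A^{-1}\nabla F=\sup_y\,(2\,\nabla F\cdot y-y\cdot Ay)\le2\sum_e\xi_e^2\,E_e\,.
\]
As a consequence,
\[
\frac{d^2}{dr^2}\log Z(s+r\,\xi)\Big|_{r=0}=\mathrm{Var}(F)-\E_s\Big[\sum_e\xi_e^2\,E_e\Big]\le0\,.
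\]
Inequality~\eqref{Mono} follows from $\partial\log Z/\partial s_e=\E_s[E_e]$. Finally, the Gibbs measure is centred and log-concave with respect to $e^{-\varepsilon|x|^2}dx$. By~\cite[Theorem~5.1]{BL}, the moments of each coordinate are bounded by those of this Gaussian.
\end{proof}

\subsection{Bibliographical comments}

Lemma~\ref{Lem:B} is a form of the B-theorem of~\cite{CFM}, with the same proof. Writing a nonconvex interaction as a Gaussian mixture, and exploiting convexity in the logarithms of the variances, is an idea from the theory of gradient fields, see~\cite{BS}.

\section{Random fields on a tree}\label{Sec3}

This section is devoted to the following result, which concerns all positive solutions.

\begin{theorem}\label{Thm:Tree}
If $\K$ is regular, then~\eqref{Sys} has exactly one positive solution.
\end{theorem}

\subsection{The field associated with a solution}

Take the complete bipartite graph in which the vertices of type A have degree $p+1$ and those of type B have degree $q+1$. Replace each edge by a path of $N$ edges, called a \emph{chain}, with vertices numbered from $0$ at the A end to $N$ at the B end. Let $H$ be the resulting finite graph. We attach the potential $(p+1)\,V_0$ to the vertices of type A, $(q+1)\,V_N$ to those of type B, and $V_j$ to the $j$-th interior vertex of each chain. The potential at a vertex $i$ is again denoted by $V_i$.

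Let $\mathbb T$ be the universal cover of $H$. It is a tree, and it inherits the chains and the potentials. We consider random \emph{positions} $x_i\in\R^d$ at its vertices and random \emph{marks} $s_e$ on its edges. A law is \emph{invariant} if it is preserved by the deck transformations. For an invariant law, an expectation at a vertex or an edge of $H$ means the expectation at any of its lifts.

Let $(u,v)$ be a positive solution of~\eqref{Sys}. Both functions are bounded and everywhere positive. Let $m=\int u^{p+1}=\int v^{q+1}$. On a finite connected union $S$ of chains of $\mathbb T$, consider the density
\begin{equation}\label{Field}
\frac1m\prod_{\text{chains of }S}\mathsf c(s,x)\prod_{i\text{ of type A}}u(x_i)^{p+1-\deg_Si}\prod_{i\text{ of type B}}v(x_i)^{q+1-\deg_Si}\,.
\end{equation}
By~\eqref{Sys}, integrating out a terminal chain gives the density of the smaller set, and the total mass is one. These densities define an invariant law $\mathbb P$ of $(s,x)$. We read from~\eqref{Field} the following properties.
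\begin{enumerate}
\item[(P1)] Given all other variables, $x_i$ has a density proportional to
\[
\exp\Big(-\,V_i(x_i)-\sum_{e\ni i}E_e(s,x)\Big)\,.
\]
\item[(P2)] Given all positions, the marks of different chains are independent. On one chain their density is proportional to
\[
\exp\Big(-\,U(s)-\sum_e\big(E_e(s,x)+\tfrac d2\,s_e\big)\Big)\,.
\]
\item[(P3)] The density on one chain is at most $C\,e^{-U(s)-\varepsilon|x|^2}$. Hence the positions have moments of all orders and $\nabla U$ is square integrable.
\end{enumerate}

\subsection{Two tools}

The first one is a way of moving two coupled variables without changing their laws.

\begin{lemma}\label{Lem:Move}
Let $(z,\theta)$ and $(z',\theta')$ be defined on the same probability space. Assume that, given $\theta$, $z$ has density $e^{-\Psi}$ on an open convex set. Here $\Psi=\Psi_\theta$ has a locally Lipschitz gradient and tends to $+\infty$ at the boundary and at infinity. Assume that $z$ and $\nabla\Psi(z)$ are square integrable, and make the same assumptions on $(z',\theta')$ and $\Psi'$. Let $\zeta$ be an independent standard Gaussian vector, and solve
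\[
\ddot z=-\,\nabla\Psi(z)\,,\quad\ddot z'=-\,\nabla\Psi'(z')\,,\quad\dot z(0)=\dot z'(0)=\zeta\,,
\]
starting from $z$ and $z'$. Then $(z(r),\theta)$ and $(z'(r),\theta')$ have laws independent of $r$, and as $r\to0$,
\[
\E|z(r)-z'(r)|^2=\E|z-z'|^2-r^2\,\E\big[(z-z')\cdot(\nabla\Psi(z)-\nabla\Psi'(z'))\big]+o(r^2)\,.
\]
\end{lemma}

\begin{proof}
The flow is global by conservation of energy. It preserves the measure $e^{-\Psi(z)-|\dot z|^2/2}\,dz\,d\dot z$ by Liouville's theorem. Thus $\nabla\Psi(z(r))$ is almost surely continuous in $r$ and has a constant $\mathrm L^2$ norm, so it is continuous in $\mathrm L^2$. Taylor's formula gives $z(r)=z+r\,\zeta-\frac12\,r^2\,\nabla\Psi(z)+o(r^2)$ in $\mathrm L^2$. The same holds for $z'$, and the term $r\,\zeta$ cancels in the difference.
\end{proof}

The second tool reduces the tree to finite graphs. If $H'$ is a cover of $H$ with $n$ sheets, there are $n$ covering maps $\mathbb T\to H'$ compatible with the projections on $H$. Pulling back a configuration on $H'$ by one of them, chosen uniformly, defines an invariant law. Its expectation at an edge $e$ of $H$ is the average over the $n$ edges of $H'$ above $e$.

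\begin{lemma}\label{Lem:Cover}
Any invariant law of marks with values in a compact metric space is a weak limit of pull-backs of markings of finite covers $H_n$ of $H$, whose girths tend to infinity.
\end{lemma}

\begin{proof}
By approximation we may assume that the marks take finitely many values. Fix $r\ge1$. For a vertex $i$ of $H$, call \emph{pattern} a marking of the ball of radius $r$ around a lift of $i$, and let $\pi_i$ be the law of this pattern. If $\{i,j\}$ is an edge, $\pi_i$ and $\pi_j$ have the same marginal on the intersection of the two adjacent balls. These are linear equations with integer coefficients. Hence the $\pi_i$ can be approximated by rational probabilities which satisfy the same equations. Let $n$ be a common denominator.

Above each $i$ take $n$ vertices, and give them patterns in the prescribed proportions. For each edge $\{i,j\}$, match the vertices above $i$ with those above $j$ so that the patterns agree on the intersection. Give each new edge the mark prescribed by the two patterns. By induction on its length, any non-backtracking path of length at most $r$ carries the marks prescribed by the pattern of its initial vertex. The pull-back therefore approximates the given law on balls of radius $r$.

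Since free groups are residually finite, $H$ has finite covers of arbitrarily large girth. Taking the fibre product with such a cover increases the girth and does not change the pull-back.
\end{proof}

\subsection{The marks determine the positions}

We now consider pairs of marks $(s_e,s'_e)\in\bar I^2$. An invariant law of $(s,s',x)$ is called \emph{$s$-adapted} if $\E|x_i|^2<\infty$ and if (P1) holds, where the other variables now include $s'$.

\begin{proposition}\label{Prop:Pos}
Two $s$-adapted laws which give the same law to $(s,s')$ are equal.
\end{proposition}

\begin{proof}
Consider the invariant laws of $(s,s',x,y)$ such that $(s,s',x)$ has the first law and $(s,s',y)$ has the second one. One of them is obtained by taking $x$ and $y$ conditionally independent. They form a weakly compact set, so we can choose one which minimizes $\sum_{i\in H}\E|x_i-y_i|^2$.

Fix a vertex $i$ of $H$. Its lifts are pairwise nonadjacent. By (P1), their positions in $x$ are independent given the marks and the other positions in $x$, and the same is true for $y$. Let us apply Lemma~\ref{Lem:Move} at all these lifts at once, with independent vectors $\zeta$. The new law is invariant and has the same two marginals. By minimality, with $z:=x-y$,
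\[
\E\Big[z_i\cdot\Big(\nabla V_i(x_i)-\nabla V_i(y_i)+\tfrac12\sum_{e=\{i,j\}}e^{-s_e}\,(z_i-z_j)\Big)\Big]\le0\,.
\]
We sum over $i\in H$. Each edge appears once from each end so that, by invariance,
\[
\sum_{i\in H}\E\big[z_i\cdot(\nabla V_i(x_i)-\nabla V_i(y_i))\big]+\tfrac12\sum_{e=\{i,j\}\in H}\E\big[e^{-s_e}\,|z_i-z_j|^2\big]\le0\,.
\]
The potentials are strictly convex, hence $x=y$ almost surely.
\end{proof}

\subsection{A monotonicity property of the marks}

Let $\mathbb P$ and $\mathbb P'$ be the laws associated with two positive solutions, and take any invariant coupling of their marks $s$ and $s'$. We \emph{extend} it as follows: given $(s,s')$, we draw $x$ and $x'$ independently, according to $\mathbb P(\,\cdot\mid s)$ and $\mathbb P'(\,\cdot\mid s')$. Then $(s,s',x)$ is $s$-adapted and $(s,s',x')$ is $s'$-adapted.

\begin{proposition}\label{Prop:Marks}
For the extended coupling, we have
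\[
\sum_{e\in H}\E\big[(s_e-s'_e)\,\big(E_e(s,x)-E_e(s',x')\big)\big]\le0\,.
\]
\end{proposition}

\begin{proof}
Let $H_n$ be the marked covers given by Lemma~\ref{Lem:Cover} for the law of $(s,s')$. On $H_n$ we draw positions according to the Gibbs measure with marks $s$, and we pull back the configuration to $\mathbb T$. By Lemma~\ref{Lem:B} the fourth moments of the positions are bounded, so these laws are tight.

Any limit is invariant and gives the prescribed law to $(s,s')$. Let us check (P1). A bounded continuous function of finitely many variables involves distinct vertices of $H_n$ once the girth is large. Its expectation is then unchanged if $x_i$ is resampled as in (P1). Resampling transforms it into another bounded continuous function, so the identity passes to the limit.

Any limit is thus $s$-adapted, and by Proposition~\ref{Prop:Pos} it is the law of $(s,s',x)$. Since the marks and the fourth moments are bounded, the expectation of $(s_e-s'_e)\,E_e(s,x)$ converges. The same argument applies to the Gibbs measure with marks $s'$. It remains to write~\eqref{Mono} on $H_n$, divide by the number of sheets and let $n\to\infty$.
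\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Tree}}

A positive solution exists by Lemma~\ref{Lem:Iter}. Let $(u,v)$ and $(u',v')$ be two of them. Among the invariant couplings of their marks, we choose one which minimizes $\sum_{e\in H}\E|s_e-s'_e|^2$, and we extend it.

By (P2) and (P3), we can apply Lemma~\ref{Lem:Move} to the marks of all chains at once, with the positions $x$ and $x'$ frozen and independent vectors $\zeta$. This gives another invariant coupling of the marks. Minimality and Proposition~\ref{Prop:Marks} show that
\[
\sum_{\text{chains of }H}\E\big[(s-s')\cdot(\nabla U(s)-\nabla U(s'))\big]\le\sum_{e\in H}\E\big[(s_e-s'_e)\,\big(E_e(s,x)-E_e(s',x')\big)\big]\le0\,.
\]
Since $U$ is strictly convex, $s=s'$ almost surely. By Proposition~\ref{Prop:Pos}, $\mathbb P=\mathbb P'$. The positions at vertices of types A and B have densities $u^{p+1}/m$ and $v^{q+1}/m$, so $u'=b\,u$ and $v'=c\,v$ for some positive constants. From~\eqref{Sys} we get $b=c^q$ and $c=b^p$, that is, $b=c=1$.\qed

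\subsection{Bibliographical comments}

The correspondence between equations like~\eqref{Sys} and Markov chains on trees is classical~\cite{Z}. Proposition~\ref{Prop:Pos} is a static version of the coupling argument of Funaki and Spohn~\cite{FS}. For convex interactions on regular trees, see~\cite{LZ}. Lemma~\ref{Lem:Cover} goes back to Bowen~\cite{Bow}, see also~\cite{BLS}. The interaction considered here is not convex, which is why a second coupling and Lemma~\ref{Lem:B} are needed.

\section{Uniqueness and stability}\label{Sec4}

\subsection{Proof of Theorems~\ref{C} and~\ref{A}}

By Proposition~\ref{Prop:Approx} and Theorem~\ref{Thm:Tree}, Proposition~\ref{Prop:Limit} applies to $\K=\G$. There is therefore a unique nonnegative optimal function of norm one. The Green function is positive in $\Omega\times\Omega$, so $|\G h|<\G|h|$ in $\Omega$ if $h$ changes sign. Optimal functions thus have a constant sign, which proves Theorem~\ref{C}.

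Now let $q=p$. The assumptions on the exponents in Theorems~\ref{A} and~\ref{C} are then the same. The embedding $\iota:\cH\to\mathrm L^{p+1}$ is compact, so~\eqref{S} has optimal functions. Since $\G=\iota\,\iota^*$, we have $\|\G\|\le1/\mathsf S$. If $f$ is optimal and $\|f\|_{p+1}=1$, its Euler-Lagrange equation is $f=\mathsf S\,\G(|f|^{p-1}f)$. Hence $|f|^{p-1}f$ achieves the norm of $\G$. By Theorem~\ref{C}, $f$ is unique up to its sign, and a multiple $u$ of $f$ solves~\eqref{LE}.

Let $w$ be a solution of~\eqref{LE} with trivial linearized kernel. Then $(w,w)$ solves~\eqref{Sys}. If $(\phi,\psi)$ is in the kernel of $1-\T'(w,w)$, the functions $\chi_\pm=\phi\pm\psi$ belong to $\cH$ and solve $\chi_\pm=\pm\,p\,\G(w^{p-1}\chi_\pm)$. We have $\chi_+=0$ by assumption, and $\chi_-=0$ because $\|\chi_-\|_\cH^2=-\,p\int w^{p-1}\chi_-^2$. Since $\T'$ is compact, $1-\T'(w,w)$ is invertible, and $w=u$ by Proposition~\ref{Prop:Limit}.\qed

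\subsection{Proof of Theorem~\ref{B}}

By compactness and Theorem~\ref{A}, any sequence with $\|f_n\|_\cH=\|u\|_\cH$ and $\delta[f_n]\to0$ has a subsequence which converges in $\cH$ to $u$ or to $-u$. By homogeneity, it is enough to consider $f$ close to $u$.

\step1 \emph{Nonnegative functions.} On a neighbourhood of $0$ in the orthogonal complement of $u$ in $\cH$, the function
\[
D(g):=\|u+g\|_\cH^2-\mathsf S\,\Big(\int(u+g)^{p+1}\Big)^{2/(p+1)}
\]
is real analytic. It satisfies $D(g)\ge\delta[u+g]$, so it is nonnegative and vanishes only at $0$. Its Hessian at $0$ is twice the identity plus a compact operator. We can therefore split $g=g_1+g_2$, with $g_1$ in a finite dimensional space, so that $D$ is uniformly convex in $g_2$ near $0$. Its minimizer $g_2=\eta(g_1)$ is analytic, $\eta(0)=0$, and
\[
D(g)\ge D\big(g_1+\eta(g_1)\big)+c\,\|g_2-\eta(g_1)\|_\cH^2\,.
\]
The first term is an analytic function of $g_1$ with an isolated zero. By the {\L}ojasiewicz inequality~\cite{Loj65}, it is at least $c\,\|g_1\|_\cH^\nu$ for some $\nu\ge2$. Hence $D(g)\ge c\,\|g\|_\cH^\nu$ near $0$. Since $D(g)=\delta[u+g]$ if $u+g\ge0$, the theorem holds for nonnegative functions.

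\step2 \emph{Sign-changing functions.} The Gagliardo form of the norm shows that $\|f\|_\cH^2\ge\|f_+\|_\cH^2+\|f_-\|_\cH^2$. Near $u$ the norm $\|f_-\|_{p+1}$ is small, and $\|f\|_{p+1}^2\le\|f_+\|_{p+1}^2+C\,\|f_-\|_{p+1}^{p+1}$. As $p+1>2$, we obtain
\[
\delta[f]\ge\delta[f_+]+\tfrac12\,\|f_-\|_\cH^2\,.
\]
We conclude by applying Step~1 to $f_+$ and using the triangle inequality.\qed

\subsection{Bibliographical comments}

For the Laplacian, uniqueness on convex domains was conjectured in~\cite{Dan}. In the plane it was proved for optimal functions by Lin~\cite{Lin}, and recently for all positive solutions in~\cite{BCDT,CLPZZ}. For the fractional Laplacian, uniqueness of ground states in $\R^d$ is due to Frank, Lenzmann and Silvestre~\cite{FL,FLS}. For balls we refer to~\cite{FW}. On other domains, the closest earlier results are asymptotic: see~\cite{DIS} for $\sigma$ or $p$ close to $1$, and~\cite{DMIS} for nearly critical exponents on symmetric domains. The use of the {\L}ojasiewicz inequality in Theorem~\ref{B} follows~\cite{ENS}.

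\section{Discussion of the method}\label{Sec5}

(i) The exponents are the degrees of a tree, so they have to be integers. The fact that the tree looks the same from both ends of an edge is what produces the squares in the proof of Proposition~\ref{Prop:Pos}. We have no substitute for other exponents.

(ii) The centre of $\Omega$ is used only in Lemma~\ref{Lem:B}, where it provides the orthogonality condition of~\eqref{CFM}. It plays the role that the centre of mass plays in the improved spectral gap of~\cite{BDNS}.

(iii) Theorem~\ref{Thm:Tree} concerns all positive solutions, but its proof is not quantitative. In the limit we do not exclude degenerate solutions of~\eqref{LE} of higher energy. For the same reason we do not know whether $u$ is nondegenerate. If it is, the proof of Theorem~\ref{B} gives the optimal exponent $\nu=2$. A quantitative version of the two coupling arguments would be the natural way to settle both points and to estimate $\kappa$.

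\end{document}
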